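\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Kc}{\mathcal K}
\DeclareMathOperator{\CH}{CH}

\title[Integral Hodge classes on intersections of quadrics]{Integral Hodge classes and Chow groups of intersections of quadrics}
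\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide the integral Hodge conjecture for a very general complete intersection of $r$ quadrics of dimension $d$, for all $r$ and $d$. It holds if $r\leq3$, if $d\leq2$, and for five further pairs $(r,d)$, and it fails in every other case. For $r\geq4$ this gives Fano counterexamples of arbitrarily large index. In large dimension we determine all the degrees in which the conjecture fails, and we show that the order of the failure grows with $r$. Finally, we find the optimal range in which the integral Chow groups of an intersection of quadrics agree with those of the ambient projective space. The proofs use hyperbolic reduction on the associated quadric fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a smooth complex complete intersection of $r$ quadrics, of dimension $d=n-r$:
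\begin{equation*}
X=\{q_1=\dots=q_r=0\}\subset\PP^n.
\end{equation*}
By the Lefschetz theorem, its integral cohomology below the middle degree is generated by the hyperplane class $h$. Above the middle, the degree of a class gives an isomorphism
\begin{equation*}
H^{2d-2k}(X,\ZZ)\simeq H_{2k}(X,\ZZ)\simeq\ZZ\qquad(0\leq 2k<d),
\end{equation*}
and all these classes are Hodge classes. Write $i_k(X)$ for the greatest common divisor of the degrees of the $k$-dimensional subvarieties of $X$; it divides $2^r$. The \emph{integral Hodge conjecture} for $X$ asserts that every integral Hodge class is algebraic. In degree $2d-2k>d$, it thus asserts that $i_k(X)=1$.

The integral Hodge conjecture is false in general \cite{AH}, and the problem is to decide it for natural classes of varieties. Koll\'ar disproved it for curve classes on very general hypersurfaces of suitable large degrees \cite{Ko92}, and his degeneration method was refined by Totaro \cite{To} and Paulsen \cite{Pau}. Unirational counterexamples were found by Colliot-Th\'el\`ene and Voisin \cite{CTV} and by Schreieder \cite{Sch}. On the other hand, the conjecture holds for uniruled and Calabi--Yau threefolds \cite{Vo06}, for curve classes on Fano fourfolds \cite{HV}, and for cubic and Gushel--Mukai fourfolds \cite{Vo07,Pe}. One may therefore ask whether it holds for complete intersections whose dimension is large compared with their degrees.

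A parallel question concerns Chow groups: for which $k$ is the push-forward $\CH_k(X)\to\CH_k(\PP^n)=\ZZ$ an isomorphism? With rational coefficients, this was studied for varieties of small degree by Paranjape \cite{Par} and by Esnault, Levine, and Viehweg \cite{ELV}. For intersections of quadrics, Hodge theory predicts the range $n-2k\geq2r$, and Otwinowska \cite{Ot} confirmed this prediction, again with rational coefficients.

We treat both questions for intersections of quadrics, with integer coefficients. It is useful to begin with the classical case $r=2$.

\subsection*{Cycles on intersections of two quadrics}
Here the integral Hodge conjecture holds because $X$ contains enough linear spaces \cite{Re}. These can be found as follows.
\begin{enumerate}
\item The pencil of quadrics through $X$ is a quadric fibration over $\PP^1$, whose generic fiber is given by the form $q_1+tq_2$ over $\CC(t)$.
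\item By Tsen's theorem, this form is a sum of hyperbolic planes and a form of rank at most two. Hence the generic fiber contains a linear space of dimension $\lfloor d/2\rfloor$.
\item By a theorem of Amer \cite{Am}, so does $X$; see also Brumer \cite{Br} for the case of points.
\end{enumerate}
For $r\geq3$ the last step breaks down. Colliot-Th\'el\`ene and Levine \cite{CTL} showed that its zero-dimensional case survives when points are replaced by zero-cycles of degree one.

\subsection*{Main result}
We apply the same replacement in every dimension. The equality $i_k(X)=1$ is then governed by the number of hyperbolic planes contained in the form $\sum\lambda_iq_i$ over the function field of $\PP^{r-1}$. The Tsen--Lang theorem bounds this number from below. To bound it from above, we start from an anisotropic diagonal form with monomial coefficients and add hyperbolic planes until the result can be written with coefficients linear in the $\lambda_i$. With two further constructions in small dimension, this gives a complete answer.

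\begin{introtheorem}[Theorem~\ref{thm:ihc}]\label{intro:ihc}
Let $X$ be a very general complex complete intersection of $r$ quadrics, of dimension $d\geq3$. The integral Hodge conjecture holds for $X$ if and only if $r\leq3$ or
\begin{equation*}
(r,d)\in\{(4,3),\ (4,4),\ (4,6),\ (5,4),\ (6,4)\}.
\end{equation*}
\end{introtheorem}

For $d\geq r$ the variety $X$ is Fano of index $d+1-r$. Thus, for each fixed $r\geq4$, the conjecture fails however large the index is.

\subsection*{Further results}
When the dimension is large, the method gives more precise information.

\subsubsection*{The degrees in which the conjecture fails}
\begin{introtheorem}[Theorem~\ref{thm:range}]\label{intro:range}
Let $r\geq3$ and $n+1\geq r2^{r-2}$. For a very general complete intersection $X\subset\PP^n$ of $r$ quadrics and $0\leq k\leq n-r$, one has
\begin{equation*}
i_k(X)=1\quad\Longleftrightarrow\quad n-2k\geq2^{r-1}.
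\end{equation*}
Moreover, $i_k(X)=2$ if $2^{r-2}+2\leq n-2k<2^{r-1}$.
\end{introtheorem}

So the conjecture fails for $k$-cycles exactly when $r<n-2k<2^{r-1}$. A general $X$ contains no linear space of dimension greater than $2n/(r+2)$. The cycles of degree one in Theorem~\ref{intro:range}, whose dimension approaches $n/2$, are therefore not accounted for by linear spaces.

\subsubsection*{The order of the failure}
\begin{introtheorem}[Theorem~\ref{thm:order}]
Let $r\geq16$, and let $X$ be a very general complete intersection of $r$ quadrics whose dimension $d$ is sufficiently large. For $k=\lfloor(d-1)/2\rfloor$, the integer $i_k(X)$ is divisible by $2^{\lfloor\sqrt r\rfloor}$.
\end{introtheorem}

\subsubsection*{Integral Chow groups}
\begin{introtheorem}[Theorem~\ref{thm:chow}]
Let $X\subset\PP^n$ be any subscheme defined by $r\geq1$ quadrics, over an algebraically closed field of characteristic different from two. If $k\geq0$ and
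\begin{equation*}
n-2k\geq\max(2r,2^{r-1}),
\end{equation*}
then the degree map $\CH_k(X)\to\ZZ$ is an isomorphism.
\end{introtheorem}

For $r\leq4$ this is the full range predicted by Hodge theory, now with integer coefficients and without a smoothness hypothesis. For $r\geq5$ the range is smaller, and Theorem~\ref{intro:range} shows that the bound $2^{r-1}$ cannot be lowered.

We do not compute $i_k(X)$ in all cases. For $r\geq5$ and $n+1<r2^{r-2}$, we decide whether the integral Hodge conjecture holds, but we do not find all the degrees in which it fails.

\subsection*{Notations \& conventions}
Varieties are complex unless another ground field is named. \emph{Very general} means outside a countable union of proper closed subsets of the space of equations. We write $\HH$ for the hyperbolic plane and $\langle a_1,\dots,a_D\rangle$ for a diagonal quadratic form. We use the Tsen--Lang theorem \cite{La} in the following form: over a field of transcendence degree $e$ over an algebraically closed field, every quadratic form in more than $2^e$ variables has a nontrivial zero.

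\section{Cycles and the associated quadric fibration}

Let $X\subset\PP^n$ be defined by $q_1,\dots,q_r$. Put $B=\PP^{r-1}$, with hyperplane class $\zeta$, and consider the quadric fibration
\begin{equation}\label{eq:fibration}
\Qc=\Bigl\{\sum_i\lambda_iq_i(x)=0\Bigr\}\subset B\times\PP^n.
\end{equation}
See \cite{ABB} for background on this fibration and on hyperbolic reduction.

\subsection{Cycles of degree one}
For $k=0$, the passage from the generic fiber to $X$ in the next proof is due to Colliot-Th\'el\`ene and Levine \cite{CTL}.

\begin{proposition}\label{prop:existence}
Let $X\subset\PP^n$ be a complete intersection of $r$ quadrics, and let $k\geq0$. If $n-2k\geq2^{r-1}$, then $i_k(X)=1$.
\end{proposition}
\begin{proof}
The generic fiber of $\Qc\to B$ is given by a quadratic form in $n+1$ variables over $\CC(B)$. If $L$ is a totally isotropic subspace of dimension $j\leq k$, then
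\begin{equation*}
\dim L^\perp/L\geq n+1-2j>2^{r-1}.
\end{equation*}
By the Tsen--Lang theorem, $L$ can be enlarged. Hence the generic fiber contains a linear $\PP^k$. Its closure $Z\subset\Qc$ has dimension $k+r-1$ and satisfies $\zeta^{r-1}h^k\cdot Z=1$.

Let $\Kc$ be the kernel of $(\lambda_1,\dots,\lambda_r):\Oc_B^{\oplus r}\to\Oc_B(1)$. On $\Qc$, the tuple $(q_1,\dots,q_r)$ is a section of the bundle $\Kc\boxtimes\Oc(2)$, of rank $r-1$, and its zero scheme is $B\times X$. The localized top Chern class \cite[Section 14.1]{Fu} of its restriction to $Z$ is a $k$-cycle class on $B\times X$. Its image in $B\times\PP^n$ is
\begin{equation*}
c_{r-1}\bigl(\Kc\boxtimes\Oc(2)\bigr)\cap[Z]=\sum_{j=0}^{r-1}(-\zeta)^j(2h)^{r-1-j}\cap[Z].
\end{equation*}
Its push-forward to $X$ therefore has degree congruent to $\zeta^{r-1}h^k\cdot Z=1$ modulo two. Since $i_k(X)$ divides $2^r$, the assertion follows.
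\end{proof}

\subsection{Divisibility of degrees}
We now pass to the opposite direction.

\begin{notation}\label{not:type}
Let $\kappa$ be an algebraically closed field of characteristic different from two, and put $K=\kappa(t_1,\dots,t_M)$. Let $v:K^\times\to\ZZ^M$ be the valuation induced by the inclusion of $K$ in $\widehat K=\kappa((t_1))\cdots((t_M))$. A quadratic form $q$ over $K$ \emph{has type $w$} if
\begin{equation*}
q\simeq w\HH\perp\langle a_1,\dots,a_D\rangle,
\end{equation*}
where $D\geq3$, the $a_j$ are nonzero, and the vectors $v(a_j)$ are pairwise distinct modulo $2\ZZ^M$. We call these vectors the \emph{values} of $q$.
\end{notation}

For a single quadric, the following statement is a standard consequence of Springer's theorem. We shall also need it for products.

\begin{proposition}\label{prop:divisibility}
Write $\ZZ^M=A_1\oplus\dots\oplus A_s$. For $1\leq i\leq s$, let $Q_i$ be the quadric of a form of type $w_i$ with values in $A_i$, and let $h_i$ be its hyperplane class. Suppose that $k_i\geq w_i$ for all $i$. Then, for every cycle $\gamma$ of dimension $\sum k_i$ on $Q_1\times\dots\times Q_s$,
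\begin{equation*}
\deg\bigl(h_1^{k_1}\cdots h_s^{k_s}\cdot\gamma\bigr)\equiv0\pmod{2^s}.
\end{equation*}
\end{proposition}
\begin{proof}
After multiplying $\gamma$ by $\prod h_i^{k_i-w_i}$, we may assume that $k_i=w_i$. Let $Q_i'$ be the quadric of the diagonal part of the $i$th form, that is, the hyperbolic reduction of $Q_i$. Rost's decomposition of an isotropic quadric \cite[Proposition 70.1]{EKM}, applied $w_i$ times, gives an isomorphism of integral Chow motives
\begin{equation*}
M(Q_i)\simeq M(Q_i')(w_i)\oplus\bigoplus_{0\leq j<w_i}\bigl(\ZZ(j)\oplus\ZZ(\dim Q_i-j)\bigr).
\end{equation*}
Regard $h_i^{w_i}$ as a morphism $M(Q_i)\to\ZZ(w_i)$. Since $\dim Q_i>2w_i$, none of the Tate summands is $\ZZ(w_i)$, so this morphism vanishes on them. On the remaining summand it is an element of $\CH^0(Q_i')=\ZZ\cdot[Q_i']$, hence a multiple of the twisted degree morphism. Taking the tensor product over $i$ and composing with $\gamma$, we find that our intersection number is the degree of a zero-cycle on $\prod Q_i'$.

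We may extend scalars to $\widehat K$. It then suffices to show that $2^s$ divides $[L:\widehat K]$ whenever $L$ is a finite extension over which every $Q_i'$ has a point. The valuation extends uniquely to $L$. If $\Gamma$ is the value group of this extension, then $[\Gamma:\ZZ^M]$ divides $[L:\widehat K]$. In a nontrivial relation $\sum a_jx_j^2=0$, two nonzero terms have the same valuation. Thus for each $i$ there is an element $b_i\in A_i\setminus2A_i$, of the form $v(a_j)-v(a_{j'})$, with $b_i/2\in\Gamma$. These $s$ elements generate a subgroup $(\ZZ/2)^s$ of $\Gamma/\ZZ^M$.
\end{proof}

\section{Degenerate intersections of quadrics}

\subsection{Specialization}
We use the specialization argument of \cite{Ko92}. Fix integers $n_i$ and $r_i$, for $1\leq i\leq s$. Let $T$ be the affine space over $\ZZ$ whose points consist of a system of $r_i$ quadratic forms on $\PP^{n_i}$ for each $i$. For a point $t$ of $T$, let $Y_t\subset\prod\PP^{n_i}$ be the product of the $s$ zero schemes.

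\begin{lemma}\label{lem:specialization}
Let $t_0$ be a point of $T$ with values in an algebraically closed field of any characteristic, and let $t\in T(\CC)$ be very general. For every subvariety of $Y_t$, there is an effective cycle on $Y_{t_0}$ with the same dimension and the same multidegrees.
\end{lemma}
\begin{proof}
For each multigraded Hilbert polynomial $P$, the relative Hilbert scheme of the family $(Y_t)$ is proper over $T$. Its image $T_P$ is therefore closed. If $t_0\notin T_P$, then $T_P(\CC)\neq T(\CC)$, because $T$ is irreducible and dominates $\operatorname{Spec}\ZZ$. It suffices to choose $t$ outside these countably many subsets.
\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose that there are $r$ complex quadratic forms in $n+1$ variables, some $K$-linear combination of which has type $w$. Then $i_k(X)$ is even for a very general complete intersection $X\subset\PP^n$ of $r$ quadrics and all $k\geq w$.
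\end{corollary}
\begin{proof}
After extension of scalars to $K$, the zero scheme of the given forms lies in a quadric of type $w$. Apply Proposition~\ref{prop:divisibility} and Lemma~\ref{lem:specialization} with $s=1$.
\end{proof}

\subsection{Hyperbolic extensions with linear coefficients}
Diagonal forms with distinct squarefree monomial coefficients are the classical examples showing that the Tsen--Lang bound is sharp; they also underlie the degenerations in \cite{Sch}. We need to make their coefficients linear. Take $K=\kappa(\lambda_1,\dots,\lambda_r)$. For a subset $I=\{i_0,\dots,i_{2m}\}\subset\{1,\dots,r\}$ of odd cardinality, put
\begin{equation*}
\lambda_I=\prod_{i\in I}\lambda_i,\qquad
c_I=\sum_{j\in\ZZ/(2m+1)}\lambda_{i_j}\,y_jy_{j+1}.
\end{equation*}
The form $c_I$ has $|I|$ variables and is linear in $\lambda$. For $I=\{i\}$ it is $\lambda_iy_0^2$.

\begin{lemma}\label{lem:cycle}
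If $|I|=2m+1$, then $c_I\simeq m\HH\perp\langle\lambda_I\rangle$.
\end{lemma}
\begin{proof}
Assume $m\geq1$. The nonzero entries of the Gram matrix correspond to the edges of a cycle of odd length. Such a cycle has no perfect matching, so only its two rotations contribute to the determinant, which equals $2\prod_{i\in I}(\lambda_i/2)$. In particular, $c_I$ is nondegenerate. The coordinate vectors with indices $1,3,\dots,2m-1$ span a totally isotropic subspace, so $c_I$ splits off $m$ hyperbolic planes. The determinant identifies the remaining summand, since constants are squares.
\end{proof}

\begin{proposition}\label{prop:models}
Let $\Sigma$ be a collection of at least three subsets of $\{1,\dots,r\}$ of odd cardinality. Let $N$ be an integer with
\begin{equation*}
N\geq\sum_{I\in\Sigma}|I|,\qquad N\equiv|\Sigma|\pmod2.
\end{equation*}
There are quadratic forms $q_1,\dots,q_r$ in $N$ variables, with integer coefficients, such that $\sum\lambda_iq_i$ has type $(N-|\Sigma|)/2$ for every choice of $\kappa$.
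\end{proposition}
\begin{proof}
Take the orthogonal sum of the forms $c_I$, for $I\in\Sigma$, and of $(N-\sum|I|)/2$ copies of the hyperbolic plane $\lambda_1xy$. By Lemma~\ref{lem:cycle}, this is a sum of hyperbolic planes and the diagonal form $\langle\lambda_I\rangle_{I\in\Sigma}$. The vectors $v(\lambda_I)$ are distinct modulo two.
\end{proof}

\subsection{Two constructions in small dimension}
In the forms above, every coefficient of degree three costs one hyperbolic plane. With five quadrics, two such coefficients can share a plane.

\begin{lemma}\label{lem:sixfold}
For $r\geq5$, a very general complete intersection $X$ of $r$ quadrics of dimension six has $i_2(X)$ even.
\end{lemma}
\begin{proof}
Consider the form in four variables
\begin{equation*}
b=\lambda_1x_1x_2+x_1(\lambda_2x_3+\lambda_4x_4)+x_2(\lambda_3x_3+\lambda_2x_4)+\lambda_5x_3x_4.
\end{equation*}
Splitting off the hyperbolic plane in $x_1,x_2$ leaves
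\begin{equation*}
\lambda_5x_3x_4-\lambda_1^{-1}(\lambda_2x_3+\lambda_4x_4)(\lambda_3x_3+\lambda_2x_4).
\end{equation*}
Let $K$ be the rational function field in the $\lambda_i$ with $i\neq5$, and set
\begin{equation*}
\lambda_5=(\lambda_2^2+\lambda_3\lambda_4)/\lambda_1.
\end{equation*}
The mixed term then vanishes, so $b\simeq\HH\perp\langle\lambda_1\lambda_2\lambda_3,\lambda_1\lambda_2\lambda_4\rangle$. Order the variables so that $\lambda_2$ comes last. Then $v(\lambda_2^2)>v(\lambda_3\lambda_4)$, and hence $v(\lambda_5)\equiv v(\lambda_1\lambda_3\lambda_4)$ modulo two.

The form $\langle\lambda_1,\dots,\lambda_r\rangle\perp b\perp c_{\{2,3,4\}}$ is a $K$-linear combination of $r$ complex forms in $r+7$ variables. It is the sum of $2\HH$ and a diagonal form whose values, modulo two, are those of
\begin{equation*}
\lambda_i\ (i\neq5),\qquad\lambda_1\lambda_3\lambda_4,\qquad\lambda_1\lambda_2\lambda_3,\qquad\lambda_1\lambda_2\lambda_4,\qquad\lambda_2\lambda_3\lambda_4.
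\end{equation*}
It thus has type two, and Corollary~\ref{cor:criterion} applies.
\end{proof}

In dimensions three and four we specialize instead to an inseparable cover in characteristic two. Koll\'ar used degenerations to inseparable covers to prove nonrationality \cite{Ko95}.

\begin{lemma}\label{lem:inseparable}
Let $d\in\{3,4\}$ and $r\geq2d-1$. A very general complete intersection $X$ of $r$ quadrics of dimension $d$ has $i_1(X)$ even.
\end{lemma}
\begin{proof}
Work over $\overline{\mathbb F}_2$. The Grassmannian of two-planes in a space of dimension $d+1$ has dimension $2d-2<r$. We can therefore choose alternating forms $b_1,\dots,b_r$ in $x_0,\dots,x_d$ with no common isotropic two-plane over any extension field. Let $f_i$ be a quadratic form with polar form $b_i$, and put
\begin{equation*}
X_0=\{y_i^2=f_i(x),\ 1\leq i\leq r\}\subset\PP^{d+r}.
\end{equation*}
The linear projection $\pi:X_0\to\PP^d$ is finite and purely inseparable.

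Suppose that $C\subset X_0$ is an integral curve of odd degree. The degree of $C\to\pi(C)$ is a power of two dividing $\deg C$, so this map is birational. Normalize a nonvanishing coordinate $x_j$ to be $1$ on $C$. The entries of $x$ then generate the function field of $C$. If $\partial$ is a nonzero derivation of this field, we have $\partial x\neq0$ and $\partial x_j=0$, so $x$ and $\partial x$ span a two-plane. But
\begin{equation*}
b_i(x,\partial x)=\partial\bigl(f_i(x)\bigr)=\partial(y_i^2)=0
\end{equation*}
for all $i$, a contradiction. Hence all curves in $X_0$ have even degree, and we conclude by Lemma~\ref{lem:specialization}.
\end{proof}

\section{The integral Hodge conjecture}

We recall two known results for a complete intersection $X\subset\PP^n$ of $r$ quadrics, of dimension $d$. First, by \cite[Th\'eor\`eme 2.1]{DM}, it contains a linear $\PP^k$ whenever
\begin{equation}\label{eq:linear}
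2k\leq d\qquad\text{and}\qquad(k+1)(n-k)\geq r\binom{k+2}{2}.
\end{equation}
Second, suppose that $X$ is very general, $r\geq3$, and $d>0$ is even. Then the Noether--Lefschetz theorem says that the rational Hodge classes in $H^d(X,\QQ)$ are the multiples of $h^{d/2}$; see \cite[Expos\'es XI and XIX]{SGA7} and \cite[Section 3.3]{VoII}.

\begin{lemma}\label{lem:reduction}
Let $X$ be very general, of dimension $d\geq3$, and put $k=\lfloor(d-1)/2\rfloor$. The integral Hodge conjecture holds for $X$ if and only if $i_k(X)=1$.
\end{lemma}
\begin{proof}
The condition is necessary because $2k<d$. If it holds, intersection with hyperplanes gives $i_j(X)=1$ for all $j\leq k$. This proves the conjecture above the middle degree, and below the middle it follows from the Lefschetz theorem.

It remains to treat $H^d(X,\ZZ)$ for even $d$. For $r\leq2$ this group is generated by the classes of linear subspaces; this is classical for $r=1$, and is proved in \cite[Chapter 3]{Re} for $r=2$. Let $r\geq3$. The group is torsion free, and $H_d(X,\ZZ)\to H_d(\PP^n,\ZZ)$ is surjective by the Lefschetz theorem. Hence $h^{d/2}$ takes the value one on an integral homology class, and is indivisible. By the Noether--Lefschetz theorem, it generates the group of integral Hodge classes.
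\end{proof}

\begin{theorem}[Theorem~\ref{intro:ihc}]\label{thm:ihc}
Let $X$ be a very general complete intersection of $r$ quadrics, of dimension $d\geq3$. The integral Hodge conjecture holds for $X$ if and only if $r\leq3$ or $(r,d)$ is one of $(4,3)$, $(4,4)$, $(4,6)$, $(5,4)$, $(6,4)$.
\end{theorem}
\begin{proof}
Put $k=\lfloor(d-1)/2\rfloor$. By Lemma~\ref{lem:reduction}, we must decide whether $i_k(X)=1$.

If $r\leq3$, then $n-2k\geq r+1\geq2^{r-1}$, and Proposition~\ref{prop:existence} applies. In the five listed cases, Equation~\eqref{eq:linear} shows that $X$ contains a linear $\PP^k$:
\begin{equation*}
\begin{array}{c|ccccc}
(r,d)&(4,3)&(4,4)&(4,6)&(5,4)&(6,4)\\ \hline
k&1&1&2&1&1\\
(k+1)(n-k)&12&14&24&16&18\\
r\binom{k+2}{2}&12&12&24&15&18
\end{array}
\end{equation*}

Now let $r\geq4$, so that $\{1,\dots,r\}$ has at least four subsets with three elements. Put $N=n+1=r+d+1$.

If $d\geq5$ is odd, let $\Sigma$ consist of the $r$ singletons and two such subsets. Then $\sum|I|=r+6\leq N$ and $N-|\Sigma|=d-1=2k$. If $d\geq8$ is even, take the singletons and three such subsets. Then $\sum|I|=r+9\leq N$ and $N-|\Sigma|=d-2=2k$. In both cases Proposition~\ref{prop:models} gives a form of type $k$, so $i_k(X)$ is even by Corollary~\ref{cor:criterion}.

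The remaining cases are $d=6$ with $r\geq5$, $d=3$ with $r\geq5$, and $d=4$ with $r\geq7$. They are covered by Lemmas~\ref{lem:sixfold} and~\ref{lem:inseparable}.
\end{proof}

\begin{remark}
In the positive cases, generality was used only in the middle degree. In all other degrees the conjecture holds for every smooth $X$.
\end{remark}

\begin{remark}
The counterexamples obtained from Proposition~\ref{prop:models} can be chosen over $\QQ$. Fix an odd prime $p$, and take any smooth complete intersection with integer equations congruent modulo $p$ to those of that proposition. A subvariety of odd degree would specialize to an effective cycle of odd degree over $\overline{\mathbb F}_p$. Proposition~\ref{prop:divisibility} excludes this in the relevant dimensions.
\end{remark}

\section{Degrees of cycles in large dimension}

\subsection{The range of degree one}
We now use all subsets of odd cardinality at once.

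\begin{lemma}\label{lem:pfister}
Let $r\geq3$ and $N\geq r2^{r-2}$. There are $r$ quadratic forms in $N$ variables such that $\sum\lambda_iq_i$ has type $\lceil(N-2^{r-1})/2\rceil$.
\end{lemma}
\begin{proof}
There are $2^{r-1}$ subsets of odd cardinality, and their cardinalities add up to $r2^{r-2}$. In Proposition~\ref{prop:models}, take all of them if $N$ is even, and all but one if $N$ is odd.
\end{proof}

\begin{theorem}[Theorem~\ref{intro:range}]\label{thm:range}
Let $r\geq3$ and $n+1\geq r2^{r-2}$, let $X\subset\PP^n$ be a very general complete intersection of $r$ quadrics, and let $0\leq k\leq n-r$. Then $i_k(X)=1$ if and only if $n-2k\geq2^{r-1}$. If $2^{r-2}+2\leq n-2k<2^{r-1}$, then $i_k(X)=2$.
\end{theorem}
\begin{proof}
If $n-2k\geq2^{r-1}$, apply Proposition~\ref{prop:existence}. Otherwise $2k\geq n+1-2^{r-1}$, and $i_k(X)$ is even by Lemma~\ref{lem:pfister} and Corollary~\ref{cor:criterion}.

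If $n-2(k+1)\geq2^{r-2}$, the intersection of the first $r-1$ quadrics carries a $(k+1)$-cycle of degree one, again by Proposition~\ref{prop:existence}. Its intersection with the Cartier divisor $X$ is a $k$-cycle of degree two on $X$.
\end{proof}

\begin{remark}
For $r=4$ the restriction on $n$ can be removed: a very general $X$ has $i_k(X)=1$ if and only if $n\geq\min(3k+4,2k+8)$. Sufficiency follows from Equation~\eqref{eq:linear} and Proposition~\ref{prop:existence}. Conversely, the four singletons and $\min(k,4)$ subsets with three elements give a form of type $k$ in $\min(3k+4,2k+8)$ variables. The corresponding zero scheme has no $k$-cycle of odd degree. Neither do its linear sections, which cover the smaller values of $n$.
\end{remark}

\subsection{Higher powers of two}
A single quadric detects only the parity of a degree. To obtain more, we degenerate to a join.

\begin{theorem}\label{thm:order}
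Let $r\geq16$ and $s=\lfloor\sqrt r\rfloor$. If $d$ is sufficiently large and $k=\lfloor(d-1)/2\rfloor$, then $2^s$ divides $i_k(X)$ for a very general complete intersection $X$ of $r$ quadrics of dimension $d$.
\end{theorem}
\begin{proof}
For large $d$ we can write $d+1=\sum_{i=1}^s(d_i+1)$, where $d_i\geq s2^{s-2}$ for all $i$ and $d_2,\dots,d_s$ are odd. Choose a very general tuple of complete intersections $X_i\subset\PP^{d_i+s}$, each of $s$ quadrics, and put $Y=\prod X_i$. Their join $J\subset\PP^{d+s^2}$ is defined by $s^2$ quadrics. After adding $r-s^2$ variables $y_j$ and the equations $y_j^2=0$, it is the support of an intersection of $r$ quadrics in $\PP^{d+r}$. By Lemma~\ref{lem:specialization}, it suffices to show that $2^s$ divides the degree of every $k$-dimensional subvariety $Z\subset J$.

Let $\pi:P\to Y$ be the bundle of lines in $\bigoplus\Oc(-h_i)$. It maps onto $J$, and we write $\xi$ for the pullback of the hyperplane class. The variety $Z$ lifts birationally to $P$: use the projection to $X_i$ if the $i$th block of coordinates does not vanish on $Z$, and a constant point of $X_i$ otherwise. By the projective bundle formula, the class of this lift is $\sum_{j=0}^{s-1}\xi^j\pi^*\gamma_j$, where $\gamma_j$ has dimension $k+1-s+j$. Moreover, $\pi_*\xi^{s-1+m}$ is the sum of all monomials of degree $m$ in the $h_i$. Hence $\deg Z$ is a sum of numbers
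\begin{equation}\label{eq:multidegree}
\deg\bigl(h_1^{k_1}\cdots h_s^{k_s}\cdot\gamma\bigr),\qquad\sum k_i\geq k+1-s,
\end{equation}
where $\gamma$ is a cycle on $Y$. We show that each of them is divisible by $2^s$.

If $2k_i>d_i$ for some $i$, the class $h_i^{k_i}$ is divisible by $\deg X_i=2^s$ in $H^{2k_i}(X_i,\ZZ)$, by the Lefschetz theorem. This settles the first case.

Otherwise, all the integers $d_i-2k_i$ are nonnegative, and those with $i\geq2$ are positive. Their sum is at most
\begin{equation*}
(d+1-s)-2(k+1-s)\leq s+1.
\end{equation*}
Each of them is therefore at most three. Since $s\geq4$, we obtain
\begin{equation*}
2k_i\geq d_i-3\geq(d_i+s+1)-2^{s-1}.
\end{equation*}
Use Lemma~\ref{lem:specialization} to specialize each $X_i$ to the zero scheme of the system of $s$ forms in Lemma~\ref{lem:pfister}. Take a separate set of variables $\lambda$ for each $i$. The specialized product then lies in a product of quadrics of types $w_i\leq k_i$, with values in complementary summands of $\ZZ^{s^2}$. Proposition~\ref{prop:divisibility} shows that $2^s$ divides the number in Equation~\eqref{eq:multidegree}.
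\end{proof}

\section{Integral Chow groups}

In this section the ground field $\kappa$ is algebraically closed, of characteristic different from two. We compute Chow groups fiber by fiber over $B$, as is done with rational coefficients in \cite{Ot,Vi}. To keep track of relations integrally, we work with the complement of $\Qc$ and with Bloch's higher Chow groups \cite{Bl86,Bl94}.

We index these by dimension, so that $\CH_l(W,i)$ is built from cycles of dimension $l+i$ on $W\times\Aff^i$. In particular, it vanishes if $l+i<0$. We use the localization sequence, homotopy invariance for affine-space bundles, and the isomorphism $\CH_l(\PP^m_F,1)\simeq F^\times$ for $-1\leq l<m$. Under this isomorphism, a constant $c$ on a subvariety $Z$ of dimension $l+1$ gives $c^{\deg Z}$. For $l=-1$, push-forward from a closed point is the field norm.

\subsection{The complement of a quadric}

\begin{lemma}\label{lem:complement}
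Let $F$ be a function field of transcendence degree $e$ over $\kappa$. Let $q$ be any quadratic form in $N\geq2$ variables over $F$, with zero scheme $Q$, and put $W=\PP_F^{N-1}\setminus Q$. If $l\geq-1$ and
\begin{equation}\label{eq:bound}
N-2l\geq\max(2e+3,\,2^e+1),
\end{equation}
then $\CH_l(W,i)=0$ for $i=0,1$.
\end{lemma}
\begin{proof}
We argue by induction on $l$. For $l=-1$ only $i=1$ needs attention. By localization, $\CH_{-1}(W,1)$ is a quotient of $F^\times$ in which all norms from closed points of $Q$ vanish. It is zero if $Q$ has an $F$-point. Otherwise $N\leq2^e$ by the Tsen--Lang theorem, while $N\geq\max(2,2e+1,2^e-1)$. This forces $e\geq3$ and $2N>2^e$. For any $f\in F^\times$, the form $q\perp(-f)q$ is then isotropic. Since $q$ is anisotropic, we obtain nonzero vectors $x,y$ with $f=q(x)/q(y)$. On a two-plane containing $x$ and $y$, the form $q$ is a multiple of the norm form of a quadratic extension $L/F$. This $L$ is the residue field of a closed point of $Q$, and $f$ is a norm from $L$. This proves the case $l=-1$.

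Next suppose that $l=0$ and $N=3$. Then $e=0$, so $F=\kappa$. We may assume that $q\neq0$, so that $Q$ is a plane conic, possibly singular. Its degree map $\CH_0(Q)\to\ZZ$ is an isomorphism. The image of $\CH_0(Q,1)$ in $\CH_0(\PP^2,1)=\kappa^\times$ contains all squares, and is therefore the whole group. Localization gives the assertion.

In all remaining cases $l\geq0$ and $N\geq l+4$. Since $N>2^e$, the form $q$ has an isotropic vector. If this vector is in the radical, then $W$ is an $\Aff^1$-bundle over the complement $W'$ of a quadric in $N-1$ variables. Hence $\CH_l(W,i)\simeq\CH_{l-1}(W',i)$, which vanishes by induction.

Otherwise write $q=x_0x_1+q'$, and let $W'$ be the complement of the hyperbolic reduction $\{q'=0\}$, in $N-2$ variables. The closed subset $W\cap\{x_0=0\}$ is an $\Aff^1$-bundle over $W'$. On its complement we may set $x_0=1$ and replace the coordinate $x_1$ by $q$. This identifies the complement with $\mathbb G_m\times\Aff^{N-2}$. We obtain an exact sequence
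\begin{equation*}
\CH_{l-1}(W',i)\longrightarrow\CH_l(W,i)\longrightarrow\CH_{l-N+2}(\mathbb G_m,i).
\end{equation*}
The pair $(N-2,l-1)$ satisfies Equation~\eqref{eq:bound}, so the first term vanishes by induction. The last term vanishes because $l-N+2\leq-2$.
\end{proof}

\subsection{The degree map}

\begin{theorem}\label{thm:chow}
Let $X\subset\PP^n_\kappa$ be defined by $r\geq1$ quadrics. If $k\geq0$ and $n-2k\geq\max(2r,2^{r-1})$, then $\deg:\CH_k(X)\to\ZZ$ is an isomorphism.
\end{theorem}
\begin{proof}
Put $U=\PP^n\setminus X$. In view of the exact sequence
\begin{equation*}
\CH_k(U,1)\longrightarrow\CH_k(X)\longrightarrow\CH_k(\PP^n)\longrightarrow\CH_k(U,0),
\end{equation*}
it suffices to prove that $\CH_k(U,i)=0$ for $i=0,1$.

Let $\Uc=(B\times\PP^n)\setminus\Qc$, with $\Qc$ as in Equation~\eqref{eq:fibration}. The fibers of $\Uc\to U$ are complements of hyperplanes in $B$, and this map is a Zariski locally trivial $\Aff^{r-1}$-bundle. Thus
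\begin{equation*}
\CH_k(U,i)\simeq\CH_j(\Uc,i),\qquad j=k+r-1.
\end{equation*}

Now consider the other projection $\Uc\to B$. Let $p\in B$ be a scheme point whose closure has dimension $e$, and put $l=j-e$. The fiber $\Uc_p$ is the complement of a quadric in $N=n+1$ variables over $\kappa(p)$, and
\begin{equation*}
N-2l=(n-2k)+1-2(r-1-e).
\end{equation*}
The inequality $n-2k\geq2r$ shows that this is at least $2e+3$. It is also at least $2^e+1$. For $e=0$ this is already clear. For $e\geq1$ it follows from $n-2k\geq2^{r-1}$, since $2^m-2m$ is nondecreasing on the positive integers. Lemma~\ref{lem:complement} therefore gives $\CH_{j-e}(\Uc_p,i)=0$.

Finally, we show by noetherian induction that $\CH_j(\Uc_S,i)=0$ for every closed subset $S\subset B$. Let $p$ be a generic point of $S$, with closure of dimension $e$. The group $\CH_{j-e}(\Uc_p,i)$ is the direct limit of the groups $\CH_j(\Uc_V,i)$ over the open neighborhoods $V$ of $p$ in $S$. Every class on $\Uc_S$ therefore vanishes over some such $V$. By localization it comes from $\Uc_{S\setminus V}$, and so it is zero by induction. Taking $S=B$ proves the theorem.
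\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[Am]{Am} M. Amer, \emph{Quadratische Formen \"uber Funktionenk\"orpern}, Dissertation, Universit\"at Mainz, 1976.

\bibitem[AH]{AH} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[ABB]{ABB} A. Auel, M. Bernardara, and M. Bolognesi, \emph{Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems}, J. Math. Pures Appl. \textbf{102} (2014), 249--291.

\bibitem[Bl86]{Bl86} S. Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. \textbf{61} (1986), 267--304.

\bibitem[Bl94]{Bl94} S. Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. \textbf{3} (1994), 537--568.

\bibitem[Br]{Br} A. Brumer, \emph{Remarques sur les couples de formes quadratiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{286} (1978), 679--681.

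\bibitem[CTL]{CTL} J.-L. Colliot-Th\'el\`ene and M. Levine, \emph{Une version du th\'eor\`eme d'Amer et Brumer pour les z\'ero-cycles}, in: Quadratic Forms, Linear Algebraic Groups, and Cohomology, Dev. Math. 18, Springer, 2010, 215--223.

\bibitem[CTV]{CTV} J.-L. Colliot-Th\'el\`ene and C. Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. \textbf{161} (2012), 735--801.

\bibitem[DM]{DM} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[SGA7]{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[EKM]{EKM} R. Elman, N. Karpenko, and A. Merkurjev, \emph{The Algebraic and Geometric Theory of Quadratic Forms}, Colloq. Publ. 56, Amer. Math. Soc., 2008.

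\bibitem[ELV]{ELV} H. Esnault, M. Levine, and E. Viehweg, \emph{Chow groups of projective varieties of very small degree}, Duke Math. J. \textbf{87} (1997), 29--58.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[HV]{HV} A. H\"oring and C. Voisin, \emph{Anticanonical divisors and curve classes on Fano manifolds}, Pure Appl. Math. Q. \textbf{7} (2011), 1371--1393.

\bibitem[Ko92]{Ko92} J. Koll\'ar, \emph{Trento examples}, in: Classification of Irregular Varieties, Lecture Notes in Math. 1515, Springer, 1992, 134--139.

\bibitem[Ko95]{Ko95} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[La]{La} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[Ot]{Ot} A. Otwinowska, \emph{Remarques sur les groupes de Chow des hypersurfaces de petit degr\'e}, C. R. Acad. Sci. Paris S\'er. I \textbf{329} (1999), 51--56.

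\bibitem[Par]{Par} K. Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. \textbf{139} (1994), 641--660.

\bibitem[Pau]{Pau} M. Paulsen, \emph{On the degree of algebraic cycles on hypersurfaces}, J. Reine Angew. Math. \textbf{790} (2022), 137--148.

\bibitem[Pe]{Pe} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. \textbf{158} (2022), 287--333.

\bibitem[Re]{Re} M. Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, University of Cambridge, 1972.

\bibitem[Sch]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[To]{To} B. Totaro, \emph{On the integral Hodge and Tate conjectures over a number field}, Forum Math. Sigma \textbf{1} (2013), e4.

\bibitem[Vi]{Vi} C. Vial, \emph{Algebraic cycles and fibrations}, Doc. Math. \textbf{18} (2013), 1521--1553.

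\bibitem[Vo03]{VoII} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry II}, Cambridge Univ. Press, 2003.

\bibitem[Vo06]{Vo06} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in: Moduli Spaces and Arithmetic Geometry, Adv. Stud. Pure Math. 45, 2006, 43--73.

\bibitem[Vo07]{Vo07} C. Voisin, \emph{Some aspects of the Hodge conjecture}, Jpn. J. Math. \textbf{2} (2007), 261--296.

\end{thebibliography}
\end{document}
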